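\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\ds}{\,\mathrm{d}s}
\newcommand{\state}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[Energy-critical Waves with Kinetic Boundary Conditions]{Uniform Space--time Bounds and Bulk--surface Splitting for the Energy-critical Wave Equation with Kinetic Boundary Conditions}
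\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing quintic wave equation on an arbitrary smooth bounded domain in three dimensions. We prove that the Strichartz norm of a solution is bounded by an explicit function of its energy and of the $H^1$-norm of its boundary trace, regardless of the boundary condition. This yields global well-posedness for all data of finite energy under kinetic boundary conditions and under boundary feedback. For Dirichlet conditions, it gives the energy-to-Strichartz estimate which had been left open for bounded domains. As an application, we show that a bulk--surface splitting converges with order one in $L^2$, uniformly on bounded sets of the energy space.
\end{abstract}

\maketitle

{\tiny{\bf Key words.} kinetic boundary conditions, energy-critical wave equation, Strichartz estimates, bulk--surface splitting}\\
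\indent
{\tiny{\bf AMS subject classifications.} {\bf 35L71}, {\bf 35L20}, {\bf 35B45}, {\bf 65M12}}

%=============================================================================
\section{Introduction}
In many vibration problems, the boundary of a body has a mass and a stiffness of its own. This is modeled by \emph{kinetic boundary conditions}, which couple the wave equation in the bulk to a wave equation on the surface~\cite{Gol06}. The semi-linear problem is locally well-posed in the energy space if the sources are locally Lipschitz from $H^1$ to $L^2$, see~\cite{Vit17}. In three dimensions, this limits the bulk nonlinearity to cubic growth. Faster growth is admitted in~\cite{Vit18} if it is balanced by nonlinear damping. The natural limit, however, is the quintic power, which is called \emph{energy-critical}.

Numerical methods for such systems include bulk--surface finite elements~\cite{HocL20}, implicit--explicit time stepping~\cite{HocL21}, and exponential integrators for rough solutions~\cite{CaoDL26}. Splitting schemes, which solve the bulk and the surface equation separately, were studied in~\cite{Alt23}. Altmann and Morandin~\cite{AltM26} reach second order by means of delay formulae. Their convergence theorem presupposes a Lipschitz continuous nonlinearity and a semi-discrete solution with four time derivatives. For the quintic problem, not even the existence of a unique global solution seems to be known, let alone a stability constant that can be read off from the data.

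The second question is difficult for classical boundary conditions as well. On $\R^3$, global well-posedness goes back to~\cite{Gri90,ShaS94}. The Strichartz norm, which governs the stability of solutions, is bounded there by a function of the energy~\cite{BahG99,Nak99}, and Tao~\cite{Tao06} gave a bound of exponential type. Uniform bounds are also available outside a strictly convex obstacle~\cite{GalG01} and on compact manifolds without boundary~\cite{Lau11,SavZ20}. On bounded domains, global well-posedness was proved by Burq, Lebeau, and Planchon~\cite{BurLP08} for Dirichlet conditions and in~\cite{BurP09} for Neumann conditions. These proofs argue by contradiction at a blow-up point and give no bound in terms of the energy. The lack of such an \emph{energy-to-Strichartz estimate} is a known obstacle in the theory of attractors~\cite{KalSZ16,SavZ20}. To the best of our knowledge, it has remained open for general bounded domains.

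In this paper, we answer both questions. Our main result, Theorem~\ref{thm:main}, states that on time intervals $I$ of length at most one,
\[
	\|u\|_{L^4(I;L^{12}(\Omega))}\le \exp\big(CR^{1200}\big)
\]
whenever $R\ge1$ bounds the energy norm of $u$, the residual $\ddot u-\Delta u+u^5$ in $L^1(I;L^2(\Omega))$, and the trace of $u$ in $H^1(I\times\partial\Omega)$. Neither a boundary condition nor a geometric hypothesis is imposed. For kinetic, Dirichlet, and feedback conditions, the trace is controlled by the energy. In all three cases we obtain a global flow which is Lipschitz continuous on bounded sets of the energy space (Theorem~\ref{thm:global}). The same estimate applies to the bulk subproblem of a splitting scheme and leads to error bounds for all solutions of finite energy (Theorem~\ref{thm:convergence}). For splitting methods on $\R^3$ at this level of regularity, we refer to~\cite{RufS25}.

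Several ingredients of the proof are classical. We use the Strichartz estimate of~\cite{BlaSS09}, the trace regularity of~\cite{LasLT86}, and the Morawetz identity on light cones~\cite{Gri90,ShaS94} in the spirit of~\cite{BahS98,BurLP08}. The subdivision of time and the selection of geometrically separated intervals are modeled on~\cite{Bou99,Nak99,Tao06}. The new element is a counting argument. A light cone can meet only a few of the selected concentration regions in a substantial way. Hence, many of them are essentially spacelike separated, which the energy does not permit. This requires no dispersive estimate and no information on reflected rays.
\smallskip

\emph{Notation.}
We write $\Box u=\ddot u-\Delta u$ and $\partial u=(\dot u,\nabla u)$. The norm of $L^q(\Omega)$ is $\|\cdot\|_q$. For a compact interval $I$, we set $L^a_IL^q=L^a(I;L^q(\Omega))$ and $\Sigma_I=I\times\Gamma$, where $\Gamma=\partial\Omega$. Further, $B(x,r)$ is an open ball in $\R^3$ and $D(x,r)=\Omega\cap B(x,r)$. Unless stated otherwise, the constants $c$, $C$ and those hidden in $\lesssim$ depend only on $\Omega$, the coefficients, and the nonlinearities.

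%=============================================================================
\section{The Energy-critical Wave Equation with Kinetic Boundary Conditions}
\label{sect:model}
In this section, we introduce the model problem and two related boundary conditions. We then collect the linear estimates for the bulk equation.

\subsection{Model problem}
Let $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary and outer normal $n$, and let $\beta>0$. With $p=\tr u$ and $\lambda=\partial_nu$, we seek a real-valued solution of
\begin{subequations}\label{eq:model}
\begin{alignat}{2}
	\ddot u-\Delta u&=f_\Omega(u)&\qquad&\text{in }\Omega,\label{eq:bulk}\\
	\ddot p-\beta\Delta_\Gamma p+p+\lambda&=f_\Gamma(p)&&\text{on }\Gamma.\label{eq:kinetic}
\end{alignat}
\end{subequations}
For $\beta=1$, this is the system studied in~\cite{AltM26}. We assume that $f_\Omega,f_\Gamma\in C^1(\R)$ satisfy
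\[
	f_\Omega(s)=-s^5+g(s),\qquad |g'(s)|\lesssim1+|s|^{\gamma-1},\qquad |f_\Gamma'(s)|\lesssim1+|s|^\nu
\]
for some $3\le\gamma<5$ and $\nu\ge1$, and that $-f_\Gamma$ has an antiderivative $W_\Gamma\ge0$. We fix an antiderivative $W_\Omega$ of $-f_\Omega$ with $1+s^6/12\le W_\Omega(s)\lesssim1+s^6$. The energy is $\E=\E_\Omega+\E_\Gamma$ with
\[
	\E_\Omega=\int_\Omega\tfrac12|\partial u|^2+W_\Omega(u),\qquad
	\E_\Gamma=\int_\Gamma\tfrac12\big(\dot p^2+\beta|\nabla_\Gamma p|^2+p^2\big)+W_\Gamma(p).
\]

For the abstract formulation, let
\[
	\calH=L^2(\Omega)\times L^2(\Gamma),\qquad
	\V=\{(u,p)\in H^1(\Omega)\times H^1(\Gamma)\mid p=\tr u\}.
\]
The quadratic form $\int_\Omega|\nabla u|^2+\int_\Gamma(\beta|\nabla_\Gamma p|^2+p^2)$ is coercive on $\V$ and defines a self-adjoint operator $\K$ on $\calH$. With $z=(u,p)$ and $f=(f_\Omega,f_\Gamma)$, system~\eqref{eq:model} reads $\ddot z+\K z=f(z)$. We call
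\[
	\state{u}=\|u\|_{H^1(\Omega)}+\|\dot u\|_2+\|p\|_{H^1(\Gamma)}+\|\dot p\|_{L^2(\Gamma)}
\]
the \emph{state norm} and note that $1+\state{u}^2\lesssim\E$.

H\"older's inequality yields
\begin{equation}\label{eq:lip}
	\|f_\Omega(u)-f_\Omega(\tilde u)\|_2\lesssim w\,\|u-\tilde u\|_6,\qquad
	\|f_\Omega(u)-f_\Omega(\tilde u)\|_{6/5}\lesssim w\,\|u-\tilde u\|_2
\end{equation}
with $w=1+\|u\|_{12}^4+\|\tilde u\|_{12}^4$. Since $H^1(\Gamma)\subset L^q(\Gamma)$ for all $q<\infty$, the same bounds hold for $f_\Gamma$ on $\Gamma$ once we add $\|p\|_{H^1(\Gamma)}^\nu+\|\tilde p\|_{H^1(\Gamma)}^\nu$ to $w$. We include these terms in $w$ whenever~\eqref{eq:kinetic} is considered.

A \emph{solution} on $I$ is a function $z\in C(I;\V)\cap C^1(I;\calH)$ with $u\in L^4_IL^{12}$ which satisfies Duhamel's formula. By~\eqref{eq:lip}, the right-hand side $f(z)$ then belongs to $L^1(I;\calH)$.

\subsection{Further boundary conditions}
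We also consider~\eqref{eq:bulk} with one of the conditions
\begin{alignat}{2}
	p&=0&\qquad&\text{on }\Gamma,\label{eq:dirichlet}\\
	\lambda+b\,\dot p&=0&&\text{on }\Gamma,\label{eq:feedback}
\end{alignat}
where $b>0$ is constant. The latter is a boundary feedback law, cf.~\cite{KomZ90}. For $b=1$, it is the absorbing boundary condition of first order. In both cases, we drop the surface terms from $\E$ and from the state norm. The state spaces are $H^1_0(\Omega)\times L^2(\Omega)$ and $H^1(\Omega)\times L^2(\Omega)$, respectively. Solutions are again defined by Duhamel's formula together with $u\in L^4_IL^{12}$.

\subsection{The bulk subproblem}
Let $I=[t_0,t_1]$. We denote by $\Y(I)$ the Banach space of all $u\in C(I;H^1(\Omega))\cap C^1(I;L^2(\Omega))$ for which
\[
	\|u\|_{\Y(I)}=\max_I\big(\|u\|_{H^1(\Omega)}+\|\dot u\|_2\big)+\|\Box u\|_{L^1_IL^2}+\|p\|_{H^1(\Sigma_I)}
\]
is finite. Note that no boundary condition is part of this definition.

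Let $W$ be one of the potentials $0$, $s^6/6$, or $W_\Omega$. For smooth $u$, we set
\[
	F=\Box u+W'(u),\qquad e=\tfrac12|\partial u|^2+W(u),\qquad \calL=\dot u^2-e.
\]
Multiplying the first equation by $\dot u$, by $\xi\cdot\nabla u$ with a smooth vector field $\xi=\xi(x)$, and by $u$, we obtain
\begin{subequations}\label{eq:multipliers}
\begin{align}
	\partial_te-\dive(\dot u\nabla u)&=F\dot u,\label{eq:mult:a}\\
	\partial_t(\dot u\,\xi\cdot\nabla u)-\dive\big((\xi\cdot\nabla u)\nabla u+\calL\xi\big)&=F\,\xi\cdot\nabla u-\calL\dive\xi-\nabla u\cdot(\nabla\xi)\nabla u,\label{eq:mult:b}\\
	\partial_t(u\dot u)-\dive(u\nabla u)&=Fu+\dot u^2-|\nabla u|^2-uW'(u).\label{eq:mult:c}
\end{align}
\end{subequations}
We integrate the first two identities over $I\times\Omega$, where we choose $\xi$ with $\xi=n$ on $\Gamma$. Since $|\calL|\le e$, this gives the energy balance and Rellich's estimate,
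\begin{gather}
	\int_\Omega e(t_1)-\int_\Omega e(t_0)=\int_{\Sigma_I}\lambda\dot p+\int_{I\times\Omega}F\dot u,\label{eq:energy}\\
	\Big|\int_{\Sigma_I}\lambda^2+\dot p^2-|\nabla_\Gamma p|^2-2W(p)\Big|\lesssim(1+|I|)\max_I\int_\Omega e+\|F\|_{L^1_IL^2}^2.\label{eq:rellich}
\end{gather}

The following lemma is due to Lasiecka, Lions, and Triggiani~\cite{LasLT86}. Since we need uniform constants and the density statement, a short proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:LLT}
Let $u^0\in H^1(\Omega)$, $\dot u^0\in L^2(\Omega)$, $G\in L^1_IL^2$, and $p\in H^1(\Sigma_I)$ with $p(t_0)=\tr u^0$. Then there is a unique $u\in\Y(I)$ with $\Box u=G$, trace $p$, and initial values $u^0,\dot u^0$. The space $C^\infty(I\times\overline\Omega)$ is dense in $\Y(I)$, and $u\mapsto\lambda=\partial_nu$ extends continuously to a map $\Y(I)\to L^2(\Sigma_I)$. For $|I|\le1$, we have
\begin{equation}\label{eq:LLT}
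	\|u\|_{\Y(I)}+\|\lambda\|_{L^2(\Sigma_I)}\lesssim\|u^0\|_{H^1(\Omega)}+\|\dot u^0\|_2+\|G\|_{L^1_IL^2}+\|p\|_{H^1(\Sigma_I)}.
\end{equation}
\end{lemma}

By density, Green's formula remains valid on $\Y(I)$. In particular, the abstract formulation of~\eqref{eq:model} is equivalent to the two separate equations with $\lambda\in L^2(\Sigma_I)$.

Next, we extend the Strichartz estimate to inhomogeneous boundary data. Let $A$ be the negative Dirichlet Laplacian on $\Omega$. We use the following two results.
\begin{itemize}
\item By~\cite[Th.~1.1]{BlaSS09}, all $\psi\in H^1_0(\Omega)$ satisfy
\begin{equation}\label{eq:BSS}
	\big\|e^{\pm it\sqrt A}\psi\big\|_{L^4_{[0,1]}L^{12}}\lesssim\big\|\sqrt A\,\psi\big\|_2.
\end{equation}
\item Let $X_1,X_2$ be Banach spaces and let the kernel $\mathsf k(t,s)$ be continuous with values in the bounded operators from $X_1$ to $X_2$. Suppose that $q\mapsto\int_0^1\mathsf k(t,s)q(s)\ds$ is bounded from $L^2(0,1;X_1)$ to $L^4(0,1;X_2)$. Then so is $q\mapsto\int_0^t\mathsf k(t,s)q(s)\ds$, and the norm grows at most by a universal factor. This is the Christ--Kiselev lemma~\cite{ChrK01}; see~\cite{SmiS00} for this form and for its use in transferring Strichartz estimates.
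\end{itemize}

\begin{lemma}\label{lem:strichartz}
For $|I|\le1$ and $u\in\Y(I)$, it holds that
\[
	\|u\|_{L^4_IL^{12}}+\|p\|_{L^6(\Sigma_I)}\lesssim\|u\|_{\Y(I)}.
\]
\end{lemma}
\begin{proof}
We may assume that $u$ is smooth and $t_0=0$. Let $\D$ denote the harmonic extension, which maps $H^s(\Gamma)$ to $H^{s+1/2}(\Omega)$ for $s\ge0$. The embeddings $H^{2/3}(\Gamma)\subset L^6(\Gamma)$ and $H^{5/4}(\Omega)\subset L^{12}(\Omega)$ and interpolation give
\[
	\|p\|_{L^6(\Gamma)}^6\lesssim\|p\|_{H^{1/2}(\Gamma)}^4\|p\|_{H^1(\Gamma)}^2,\qquad
	\|\D p\|_{12}^4\lesssim\|p\|_{H^{1/2}(\Gamma)}^2\|p\|_{H^1(\Gamma)}^2.
\]
Since $\|p\|_{H^{1/2}(\Gamma)}\lesssim\|u\|_{H^1(\Omega)}$, integration over $I$ yields the claimed bounds for $p$ and $\D p$.

The remainder $y=u-\D p$ vanishes on $\Gamma$ and solves $\ddot y+Ay=\Box u-\D\ddot p$. Duhamel's formula and one integration by parts in time show that
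\begin{multline*}
	y(t)=\cos(t\sqrt A)\,y(0)+\frac{\sin(t\sqrt A)}{\sqrt A}\,\dot u(0)+\int_0^t\frac{\sin((t-s)\sqrt A)}{\sqrt A}\,\Box u(s)\ds\\
	-\int_0^t\cos((t-s)\sqrt A)\,\D\dot p(s)\ds.
\end{multline*}
The first three terms are bounded by~\eqref{eq:BSS} and Minkowski's inequality.

For the last term, let $\Pi_N$ be the projection onto the first $N$ eigenfunctions of $A$. Take $\psi$ in the range of $\Pi_N$ and set $v(s)=e^{\mp is\sqrt A}A^{-1/2}\psi$. For $q\in L^2(\Sigma_{[0,1]})$, Green's formula and~\eqref{eq:LLT} imply
\[
	\Big|\int_0^1(\D q,Av)_{L^2(\Omega)}\ds\Big|=\Big|\int_0^1(q,\partial_nv)_{L^2(\Gamma)}\ds\Big|\lesssim\|q\|_{L^2(\Sigma_{[0,1]})}\|\psi\|_2.
\]
By duality, this means that
\[
	\Big\|\sqrt A\int_0^1e^{\pm is\sqrt A}\,\Pi_N\D q(s)\ds\Big\|_2\lesssim\|q\|_{L^2(\Sigma_{[0,1]})}.
\]
In view of~\eqref{eq:BSS}, the operator $q\mapsto\int_0^1\cos((t-s)\sqrt A)\Pi_N\D q(s)\ds$ is therefore bounded from $L^2(\Sigma_{[0,1]})$ to $L^4_{[0,1]}L^{12}$, uniformly in $N$. We apply the Christ--Kiselev lemma with $q=\dot p$, extended by zero, and conclude with Fatou's lemma as $N\to\infty$.
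\end{proof}

By Lemma~\ref{lem:strichartz} and~\eqref{eq:lip}, the map $u\mapsto W'(u)$ is continuous from $\Y(I)$ to $L^1_IL^2$. Hence, \eqref{eq:energy} and~\eqref{eq:rellich} hold for all $u\in\Y(I)$.

\begin{lemma}\label{lem:linear}
Let $|I|\le1$. Consider $\Box u=G$ with $G\in L^1_IL^2$ and one of the conditions \eqref{eq:kinetic}, \eqref{eq:dirichlet}, or~\eqref{eq:feedback}. In the first case, replace $f_\Gamma(p)$ by a given $G_\Gamma\in L^1(I;L^2(\Gamma))$, and otherwise set $G_\Gamma=0$. Then the solution given by Duhamel's formula lies in $\Y(I)$ and satisfies
\[
	\max_I\state{u}+\|u\|_{\Y(I)}+\|u\|_{L^4_IL^{12}}\lesssim\state{u(t_0)}+\|G\|_{L^1_IL^2}+\|G_\Gamma\|_{L^1(I;L^2(\Gamma))}.
\]
\end{lemma}
\begin{proof}
In each case, the linear problem generates a strongly continuous semigroup on the state space, which bounds $\max_I\state u$. By Lemma~\ref{lem:strichartz}, it remains to bound $p$ in $H^1(\Sigma_I)$. This is trivial for~\eqref{eq:dirichlet} and follows from the definition of the state norm for~\eqref{eq:kinetic}.

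For~\eqref{eq:feedback}, first take initial data in the domain of the generator and a smooth $G$. Then $u\in C(I;H^2(\Omega))\cap C^1(I;H^1(\Omega))$, so that $u\in\Y(I)$. With $W=0$ and $\lambda=-b\dot p$, the balance~\eqref{eq:energy} bounds $\dot p$ and $\lambda$ in $L^2(\Sigma_I)$. Then~\eqref{eq:rellich} bounds $\nabla_\Gamma p$, and the trace theorem bounds $p$. General data are reached by density.
\end{proof}

%=============================================================================
\section{Bulk--surface Splitting}\label{sect:splitting}
To decouple~\eqref{eq:model}, we use delay formulae as in~\cite{AltM26}. We apply them to the flux $\lambda$ and solve both subproblems exactly.

Let $0<\tau\le1$ be the step size, $k\ge1$ an integer, and $Ev(t)=v(t)-v(t-\tau)$. The delay formula
\[
	(1-E^k)v(t)=\sum_{j=1}^k(-1)^{j+1}\binom kj\,v(t-j\tau)
\]
approximates $v(t)$ by past values. For $k=1$ it equals $v(t-\tau)$, and $k=4$ is the choice made in~\cite{AltM26}. We prescribe a \emph{history} $\hat\lambda\in L^\infty(-k\tau,0;L^2(\Gamma))$, where $\hat\lambda=0$ is admissible. Starting from the initial data of~\eqref{eq:model}, the scheme reads
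\begin{subequations}\label{eq:scheme}
\begin{gather}
	\ddot{\hat p}-\beta\Delta_\Gamma\hat p+\hat p=f_\Gamma(\hat p)-(1-E^k)\hat\lambda,\label{eq:scheme:surf}\\
	\Box\hat u=f_\Omega(\hat u),\qquad\tr\hat u=\hat p,\qquad\hat\lambda=\partial_n\hat u.\label{eq:scheme:bulk}
\end{gather}
\end{subequations}
On an interval $[j\tau,(j+1)\tau]$, the term $(1-E^k)\hat\lambda$ is known from earlier steps. Thus, one time step consists of the surface problem~\eqref{eq:scheme:surf}, followed by the Dirichlet problem~\eqref{eq:scheme:bulk}.

The surface problem has a unique solution on the whole step, because $f_\Gamma\colon H^1(\Gamma)\to L^2(\Gamma)$ is Lipschitz on bounded sets and $W_\Gamma\ge0$. The bulk problem is energy-critical with rough boundary data. Its solvability is shown in Corollary~\ref{cor:bulk}. For the analysis, we note that $\hat z=(\hat u,\hat p)$ solves the perturbed system
\begin{equation}\label{eq:perturbed}
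	\ddot{\hat z}+\K\hat z=f(\hat z)+(0,E^k\hat\lambda).
\end{equation}

%=============================================================================
\section{Stability and Convergence Analysis}\label{sect:analysis}
We first prove the space--time bound for the bulk equation and then draw the consequences for the coupled system and the splitting. Let $|I|\le1$ and $R\ge1$. The hypothesis of the bulk estimate is
\begin{equation}\label{eq:hyp}
	\max_I\big(\|u\|_{H^1(\Omega)}+\|\dot u\|_2\big)+\|F\|_{L^1_IL^2}+\|p\|_{H^1(\Sigma_I)}\le R.
\end{equation}
In Lemmas~\ref{lem:graph}--\ref{lem:bubble}, we assume that $u\in C^\infty(I\times\overline\Omega)$, that $W(s)=s^6/6$, and that~\eqref{eq:hyp} holds with $F=\Box u+u^5$. This setting is invariant under time reversal.

The first interpolation inequality in the proof of Lemma~\ref{lem:strichartz} gives $\int_{\Sigma_I}p^6\lesssim R^6$. Hence, \eqref{eq:rellich} bounds $\lambda$, and we have
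\begin{equation}\label{eq:budget}
	\max_I\int_\Omega\big(|\partial u|^2+u^6\big)+\int_{\Sigma_I}\big(|\partial u|^2+u^6\big)\lesssim R^6.
\end{equation}

\subsection{Estimates on light cones}
Let $\phi\le\psi$ be Lipschitz functions from $\overline\Omega$ to $I$. For a scalar function $Q$ and a vector field $P$ of class $C^1$, Gauss' theorem applied to $x\mapsto\int_{\phi(x)}^{\psi(x)}P\dt$ yields
\begin{multline}\label{eq:gauss}
	\int_\Omega(Q+P\cdot\nabla\psi)\big|_{t=\psi(x)}\dx-\int_\Omega(Q+P\cdot\nabla\phi)\big|_{t=\phi(x)}\dx\\
	=\int_\Omega\int_\phi^\psi(\partial_tQ-\dive P)+\int_\Gamma\int_\phi^\psi P\cdot n.
\end{multline}
We first bound the energy on spacelike and lightlike graphs.

\begin{lemma}\label{lem:graph}
There is a constant $C_1$ such that every $1$-Lipschitz function $\phi\colon\R^3\to I$ satisfies
\[
	\int_\Omega\big((\dot u+\nabla u\cdot\nabla\phi)^2+u^6\big)\big|_{t=\phi(x)}\dx\le C_1R^6.
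\]
\end{lemma}
\begin{proof}
We apply~\eqref{eq:gauss} with $Q=e$ and $P=\dot u\nabla u$ between the initial time of $I$ and the graph of $\phi$. Because of $|\nabla\phi|\le1$,
\[
	e+\dot u\,\nabla u\cdot\nabla\phi\ge\tfrac12(\dot u+\nabla u\cdot\nabla\phi)^2+\tfrac16u^6.
\]
All other terms are bounded by $CR^6$ due to~\eqref{eq:mult:a}, \eqref{eq:hyp}, and~\eqref{eq:budget}.
\end{proof}

The next lemma shows that a light cone carries potential energy on a limited number of scales only. The position of its apex relative to $\Gamma$ plays no role, since the boundary terms are counted in the same way as the flux through the mantle.

\begin{lemma}\label{lem:cone}
There are constants $0<c_2<1$ and $C_2$ with the following property. Let $(t_*,x_*)\in\R\times\R^3$ and $0<\eps\le1$. Let $t_1,\dots,t_m\in I$ lie on the same side of $t_*$, and assume that $s_i=|t_i-t_*|>0$ satisfies $s_{i+1}\le c_2\eps R^{-6}s_i$ for $i<m$. Then
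\[
	\#\Big\{i\ \Big|\ \int_{D(x_*,s_i)}u(t_i)^6\dx\ge\eps\Big\}\le C_2R^6\eps^{-3}.
\]
\end{lemma}
\begin{proof}
After a translation and possibly a time reversal, we have $(t_*,x_*)=(0,0)$ and $t_i=s_i$. For $t>0$, we define $Z=t\dot u+x\cdot\nabla u+u$ and
\[
	Q=te+\dot u\,(x\cdot\nabla u+u)+\frac{\dive(xu^2)}{2t},\qquad
	P=Z\nabla u+\calL x+\partial_t\Big(\frac{xu^2}{2t}\Big).
\]
The last terms of $Q$ and $P$ cancel in $\partial_tQ-\dive P$. Adding $t$ times~\eqref{eq:mult:a}, \eqref{eq:mult:b} with $\xi=x$, and~\eqref{eq:mult:c}, we thus obtain the Morawetz identity
\begin{equation}\label{eq:morawetz}
	\partial_tQ-\dive P=FZ-\tfrac13u^6.
\end{equation}
Expanding $Z^2$ shows that
\[
	Q=\frac{Z^2}{2t}+\frac{t^2|\nabla u|^2-(x\cdot\nabla u)^2}{2t}+\frac{u^2}t+\frac t6\,u^6.
\]
In the cone $|x|\le t$, we therefore have
\begin{equation}\label{eq:pointwise}
	Q\ge\frac t6\,u^6,\qquad Q+|P|\lesssim t\big(|\partial u|^2+u^6\big)+\frac{u^2}t.
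\end{equation}
On the mantle $|x|=t$, set $\omega=x/|x|$ and $u_r=\omega\cdot\nabla u$. Since $e+\calL=\dot u^2$, we find there
\[
	Q+P\cdot\omega=t(\dot u+u_r)^2+2u(\dot u+u_r)+\frac{u^2}t\le2t(\dot u+u_r)^2+\frac{2u^2}t.
\]

For $i<m$, let $I_i=[s_{i+1},s_i]$ and $S_i=\{x\in\Omega\mid|x|\in I_i\}$, and define
\[
	\mu_i=\int_{S_i}\big((\dot u+u_r)^2+u^6\big)\big|_{t=|x|}\dx+\int_{\Sigma_{I_i}}\big(|\partial u|^2+u^6\big)+R\,\|F\|_{L^1_{I_i}L^2}.
\]
Lemma~\ref{lem:graph} with $\phi=\min\{s_1,\max\{s_m,|x|\}\}$, together with~\eqref{eq:hyp} and~\eqref{eq:budget}, yields
\begin{equation}\label{eq:sum}
	\sum_{i<m}\mu_i\lesssim R^6.
\end{equation}

Now apply~\eqref{eq:gauss} with $\phi=\min\{s_i,\max\{s_{i+1},|x|\}\}$ and $\psi=s_i$. Writing $K_i=\{(t,x)\mid t\in I_i,\ |x|<t\}$ and dropping the nonpositive term in~\eqref{eq:morawetz}, we get
\begin{multline*}
	\frac{s_i}6\int_{D(0,s_i)}u(s_i)^6\le\int_{D(0,s_{i+1})}Q(s_{i+1})+\int_{S_i}(Q+P\cdot\omega)\big|_{t=|x|}\dx\\
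	+\int_{K_i\cap\Sigma_I}|P|+\int_{K_i\cap(I\times\Omega)}|FZ|.
\end{multline*}
We estimate the four terms on the right. Since $\|u\|_{L^2(D(0,t))}\lesssim t\|u\|_6$, the first one is at most $Cs_{i+1}R^6$ and the last one is at most $Cs_i\mu_i$. For the other two, H\"older's inequality and $|\Gamma\cap B(0,t)|\lesssim t^2$ give
\begin{align*}
	\int_{S_i}\frac{u(|x|,x)^2}{|x|}\dx&\le\mu_i^{1/3}\Big(\int_{B(0,s_i)}|x|^{-3/2}\dx\Big)^{2/3}\lesssim s_i\,\mu_i^{1/3},\\
	\int_{K_i\cap\Sigma_I}\frac{u^2}t&\lesssim\mu_i^{1/3}\Big(\int_0^{s_i}t^{1/2}\dt\Big)^{2/3}\lesssim s_i\,\mu_i^{1/3}.
\end{align*}
Their remaining parts are at most $Cs_i\mu_i$ by~\eqref{eq:pointwise} and the bound on the mantle. Altogether,
\[
	\int_{D(0,s_i)}u(s_i)^6\le C\Big(\frac{s_{i+1}}{s_i}R^6+\mu_i+\mu_i^{1/3}\Big).
\]
We choose $c_2$ with $Cc_2\le\frac12$. Then $\mu_i\ge c\,\eps^3$ for every $i<m$ for which the left-hand side is at least $\eps$. The claim follows from~\eqref{eq:sum}, where the index $m$ adds at most one to the count.
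\end{proof}

\subsection{Space--time stability}
We now show that a time interval which contributes to the space--time norm contains a concentration of potential energy in a ball whose radius is the length of the interval.

\begin{lemma}\label{lem:bubble}
There are constants $c_3,c_4\in(0,1)$ such that the following holds with $\eta=c_3R^{-1}$ and $\kappa=c_4R^{-162}$ for every interval $I'\subset I$.
\begin{enumerate}
\item If $\|u\|_{L^8_{I'}L^8}\le\eta$, then $\|u\|_{L^4_{I'}L^{12}}\lesssim R$.
\item If $\|u\|_{L^8_{I'}L^8}=\eta$, then there are $t\in I'$ and $x\in\overline\Omega$ with $\int_{D(x,|I'|)}u(t)^6\ge\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=\|u\|_{L^4_{I'}L^{12}}$. By H\"older's inequality, $\|u^5\|_{L^1_{I'}L^2}\le\eta^2S^3$. Lemma~\ref{lem:strichartz} thus gives $S\le C(R+\eta^2S^3)$, and the same holds on all subintervals of $I'$. If $16\,C^3c_3^2\le1$, a continuity argument in the right endpoint shows $S\le2CR$.

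For the second claim, let $r=|I'|$ and let $\sigma>0$ be the maximum of $\|u(t)\|_{L^6(D(x,r))}$ over $t\in I'$ and $x\in\overline\Omega$. We may assume $\sigma\le1$. With $a=\sigma^{1/3}r^{-1/2}$ and $v=\max\{|u|-a,0\}$, we have the pointwise bounds
\[
	u^8\le4a^2u^6+2^8v^8,\qquad r^{-2}v^2\le r^{-2}a^{-4}u^6=\sigma^{-4/3}u^6.
\]
Cover $\overline\Omega$ by balls $B(x_j,r)$ with $x_j\in\overline\Omega$ such that the doubled balls have bounded overlap. Sobolev's inequality on $\Omega$, applied to cut-offs of $v$, yields at each time
\[
	\sum_j\|v\|_{L^6(D(x_j,r))}^2\lesssim\|\nabla u\|_2^2+r^{-2}\|v\|_2^2\lesssim\sigma^{-4/3}R^6.
\]
Consequently,
\[
	\int_\Omega v^8\le\sum_j\|v\|_{L^6(D(x_j,r))}^4\|u\|_{12}^4\lesssim\sigma^{2/3}R^6\|u\|_{12}^4.
\]
Integrating over $I'$, we obtain $\eta^8\lesssim\sigma^{2/3}R^6(1+S^4)\lesssim\sigma^{2/3}R^{10}$. Hence, $\sigma^6\ge c\,R^{-162}$.
\end{proof}

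We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $|I|\le1$, $R\ge1$, and $u\in\Y(I)$. If~\eqref{eq:hyp} holds with $F=\Box u-f_\Omega(u)$, then
\[
	\|u\|_{L^4_IL^{12}}\le\exp\big(CR^{1200}\big),
\]
where $C$ depends only on $\Omega$ and $f_\Omega$.
\end{theorem}
\begin{proof}
In the first three steps, we assume that $u$ is smooth and $g=0$. We divide $I$ into $J$ consecutive intervals on which the $L^8L^8$-norm of $u$ equals $\eta$ and a last interval on which it is at most $\eta$. Lemma~\ref{lem:bubble} shows that $\|u\|_{L^4_IL^{12}}^4\lesssim(J+1)R^4$. It also provides each of the $J$ intervals with a marked time and a concentration ball. We define
\begin{gather*}
	M=\Big\lfloor\frac{2C_1R^6}\kappa\Big\rfloor+1,\qquad\eps=\frac\kappa{2M},\qquad N=\big\lceil C_2R^6\eps^{-3}\big\rceil,\\
	m=M(N+1),\qquad L=5+\Big\lceil\frac{6R^6}{c_2\eps}\Big\rceil
\end{gather*}
and claim that $J<L^{2m}$. Since $M\lesssim R^{168}$, $\eps^{-1}\lesssim R^{330}$, $m\lesssim R^{1164}$, and $L\lesssim R^{336}$, this implies the stated bound. Suppose that $J\ge L^{2m}$.

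\emph{Step 1: Separated scales.}
We apply Lemma~\ref{lem:selection}. Possibly after reversing time, we obtain $m$ intervals with marked times $t_1<\dots<t_m$ and lengths $r_i$, as well as numbers $d_i>0$, such that
\begin{equation}\label{eq:selected}
	\frac{d_i}3\le t_j-t_i\le d_i,\qquad\max\{r_j,d_j\}\le\frac{d_i}{L-2}\qquad\text{for }i<j.
\end{equation}
The centers $x_i$ of the corresponding balls satisfy $\int_{D(x_i,r_i)}u(t_i)^6\ge\kappa$.

\emph{Step 2: Removing causal contact.}
For $i<j$, let
\[
	D_{ij}=D(x_j,\,t_j+r_j-t_i).
\]
This is the section at time $t_i$ of the backward light cone with apex $(t_j+r_j,x_j)$. We say that $j$ \emph{sees} $i$ if $\int_{D_{ij}}u(t_i)^6\ge\eps$.

Fix $j$. By~\eqref{eq:selected}, the radii $s_i=t_j+r_j-t_i$ with $i<j$ lie in $[d_i/3,2d_i]$. For $i+1<j$, it follows that
\[
	\frac{s_{i+1}}{s_i}\le\frac6{L-2}\le c_2\eps R^{-6}.
\]
Lemma~\ref{lem:cone} therefore shows that $j$ sees at most $N$ indices.

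We now pick the largest available index, discard all indices it sees, and repeat. Each round uses up at most $N+1$ indices. Since $m=M(N+1)$, we obtain a set $\mathcal S$ of $M$ indices, none of which sees another.

\emph{Step 3: A spacelike graph with too much energy.}
For $i\in\mathcal S$, we define
\[
	U_i=D(x_i,r_i)\setminus\bigcup_{j\in\mathcal S,\ j>i}D_{ij}.
\]
By Step~2, we have $\int_{U_i}u(t_i)^6\ge\kappa-M\eps=\kappa/2$. If $i<j$ belong to $\mathcal S$, $y\in U_i$, and $y'\in U_j$, then
\[
	|y-y'|\ge|y-x_j|-|y'-x_j|>(t_j+r_j-t_i)-r_j=t_j-t_i.
\]
Hence, the sets $U_i$ are disjoint, and the function which equals $t_i$ on $U_i$ is $1$-Lipschitz on their union. We extend it to a $1$-Lipschitz function on $\R^3$ and truncate it so that its values lie in $I$. For the resulting function $\phi$, Lemma~\ref{lem:graph} gives
\[
	\frac{M\kappa}2\le\sum_{i\in\mathcal S}\int_{U_i}u(t_i)^6\dx\le\int_\Omega u(\phi(x),x)^6\dx\le C_1R^6.
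\]
This contradicts the choice of $M$ and proves the claim.

\emph{Step 4: The general case.}
For $g=0$, the bound extends to $u\in\Y(I)$. Indeed, smooth functions are dense, and both $\|u\|_{L^4_IL^{12}}$ and the left-hand side of~\eqref{eq:hyp} are continuous on $\Y(I)$.

For general $g$, we have $\Box u+u^5=F+g(u)$. Let $\Phi$ be the bound just proved, with $R+1$ in place of $R$. From $\||u|^\gamma\|_2\le\|u\|_6^{6-\gamma}\|u\|_{12}^{2\gamma-6}$, we obtain on every interval $I'\subset I$ that
\[
	\|g(u)\|_{L^1_{I'}L^2}\lesssim|I'|+R^{6-\gamma}\,|I'|^{(5-\gamma)/2}\,\|u\|_{L^4_{I'}L^{12}}^{2\gamma-6}.
\]
Let $|I'|\le\exp(-C'R^{1200})$ with $C'$ large. If $\|u\|_{L^4_{I'}L^{12}}\le2\Phi$, then $\|g(u)\|_{L^1_{I'}L^2}\le1$, and the case $g=0$ improves the bound to $\Phi$. By continuity in the right endpoint, $\|u\|_{L^4_{I'}L^{12}}\le\Phi$ holds on all such intervals. Summing over a partition of $I$ completes the proof.
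\end{proof}

\begin{remark}
Weak damping can be absorbed in $F$. In particular, Theorem~\ref{thm:main} applies to solutions of $\Box u+\alpha\dot u=f_\Omega(u)+F$ with $p=0$ and a time-dependent force $F$. It bounds their $L^4L^{12}$-norm on each unit interval by the energy and the size of $F$ on this interval. This is the energy-to-Strichartz estimate discussed in~\cite{KalSZ16,SavZ20}.
\end{remark}

\subsection{Global well-posedness}
It remains to verify~\eqref{eq:hyp} for the boundary conditions of Section~\ref{sect:model}.

\begin{theorem}\label{thm:global}
Consider~\eqref{eq:bulk} with the kinetic condition~\eqref{eq:kinetic}, the Dirichlet condition~\eqref{eq:dirichlet}, or the feedback condition~\eqref{eq:feedback}. For all initial data in the state space, there is a unique solution on $[0,\infty)$. Its energy is constant in the first two cases and nonincreasing in the third.

Moreover, let $u$ and $\tilde u$ be solutions with initial energy at most $\E_0$. Then, with $K=\exp(C\E_0^{600})$, it holds for all $t\ge0$ that
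\begin{equation}\label{eq:global}
	\int_t^{t+1}\|u\|_{12}^4\ds\le K,\qquad\state{u(t)-\tilde u(t)}\le e^{K(1+t)}\state{u(0)-\tilde u(0)}.
\end{equation}
\end{theorem}
\begin{proof}
\emph{Local existence.}
Let $\rho-1$ be the maximal state norm on $[0,1]$ of the solution of the homogeneous linear problem. On $I=[0,t_1]$, consider the functions with continuous state which satisfy $\max_I\state u\le\rho$ and $\|u\|_{L^4_IL^{12}}\le\eps$. They form a complete metric space with respect to the sum of these two norms. By~\eqref{eq:lip} and Lemma~\ref{lem:linear}, the nonlinear term in Duhamel's formula has norm and Lipschitz constant at most $C(\rho)(t_1+\eps^4)$ on this set. We first choose $\eps$ small. Then we choose $t_1\le\eps^4$ such that the linear solution has $L^4_IL^{12}$-norm at most $\eps/2$. Banach's fixed point theorem now gives a solution.

\emph{Uniqueness.}
For two solutions on an interval $[t_0,t]$ of length at most one, Lemma~\ref{lem:linear}, \eqref{eq:lip}, and Gr\"onwall's lemma yield
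\begin{equation}\label{eq:gronwall}
	\state{u(t)-\tilde u(t)}\le C\exp\Big(C\int_{t_0}^tw\ds\Big)\state{u(t_0)-\tilde u(t_0)}.
\end{equation}

\emph{A priori bound.}
By Lemma~\ref{lem:linear}, a solution belongs to $\Y(I)$ for every compact interval $I$ of existence. We use~\eqref{eq:energy} with $W=W_\Omega$ and $F=0$, and we let $|I|\le1$.

In the Dirichlet case, the energy is conserved and $p=0$. In the kinetic case, the surface equation gives $\frac{\mathrm d}{\mathrm dt}\E_\Gamma=-\int_\Gamma\lambda\dot p$. Thus, $\E$ is conserved and $\|p\|_{H^1(\Sigma_I)}^2\lesssim\E_0$. In the feedback case, the energy decreases and $b\,\|\dot p\|_{L^2(\Sigma_I)}^2\le\E_0$. Since $\lambda=-b\dot p$ and $W_\Omega\ge0$, estimate~\eqref{eq:rellich} implies $\|\nabla_\Gamma p\|_{L^2(\Sigma_I)}^2\lesssim\E_0$, and the trace theorem bounds $p$.

In all cases, \eqref{eq:hyp} holds with $R=C\E_0^{1/2}$. Theorem~\ref{thm:main} then gives the first bound in~\eqref{eq:global} on every interval of existence of length at most one.

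\emph{Continuation.}
Suppose that the maximal time of existence $T^*$ is finite. By the a priori bound and~\eqref{eq:lip}, the nonlinear terms are integrable up to $T^*$ with values in $L^2$. Lemma~\ref{lem:linear} extends the solution to $[0,T^*]$, and the local result extends it further. This is a contradiction. Finally, iterating~\eqref{eq:gronwall} over unit intervals gives the second bound in~\eqref{eq:global}, after enlarging $C$.
\end{proof}

The following corollary shows that the scheme~\eqref{eq:scheme} is well-defined for every step size $\tau\le1$.

\begin{corollary}\label{cor:bulk}
Let $|I|\le1$ and let $u^0$, $\dot u^0$, and $p$ be as in Lemma~\ref{lem:LLT}. Then there is a unique $u\in\Y(I)$ with $\Box u=f_\Omega(u)$, trace $p$, and initial values $u^0,\dot u^0$.
\end{corollary}
\begin{proof}
We repeat the previous proof with Lemmas~\ref{lem:LLT} and~\ref{lem:strichartz} in place of Lemma~\ref{lem:linear}. Only the energy bound requires a new argument. Let $\bar\E$ be the maximum of $\E_\Omega$ on an interval of existence $I'=[t_0,t]$. The given data satisfy $p\in H^1(\Sigma_I)\subset L^6(\Sigma_I)$. Hence, \eqref{eq:rellich} gives $\|\lambda\|_{L^2(\Sigma_{I'})}^2\le C\bar\E+C(p)$. By~\eqref{eq:energy},
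\[
	\bar\E\le\E_\Omega(t_0)+\big(C\bar\E+C(p)\big)^{1/2}\|\dot p\|_{L^2(\Sigma_I)},
\]
which bounds $\bar\E$ independently of $t$.
\end{proof}

Higher regularity is propagated as well, with a growth rate that depends only on the energy.

\begin{corollary}\label{cor:regularity}
Let $z$ solve~\eqref{eq:model} with initial data $z^0\in D(\K)$ and $\dot z^0\in\V$ of energy at most $\E_0$. Set $\mathsf D=\|\dot z^0\|_\V+\|\K z^0\|_\calH+\|f(z^0)\|_\calH$. Then, with $K=\exp(C\E_0^{600})$ and for all $T>0$,
\[
	\|u\|_{L^\infty(0,T;H^2(\Omega))}+\|u\|_{L^\infty((0,T)\times\Omega)}\le e^{K(1+T)}\,\mathsf D.
\]
\end{corollary}
\begin{proof}
If $\K z\in\calH$, then $\Delta u\in L^2(\Omega)$ and hence $\partial_nu\in H^{-1/2}(\Gamma)$. Elliptic regularity gives first $p\in H^{3/2}(\Gamma)$ and then $u\in H^2(\Omega)$. Thus, $\|u\|_\infty\lesssim\|u\|_{H^2(\Omega)}\lesssim\|\K z\|_\calH$. In particular, $\mathsf D$ is finite.

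Let $\delta(t)$ be the distance in the state norm between the state at time $t$ and the initial state. Duhamel's formula and~\eqref{eq:lip} with $\tilde u=u(0)$ give $\delta(t)\lesssim t\,\mathsf D+\int_0^tw\,\delta\ds$. By Gr\"onwall's lemma, $\delta(h)\lesssim h\,\mathsf D$ for small $h$. We apply~\eqref{eq:global} to $u$ and $u(\cdot+h)$ and let $h\to0$. This shows that
\[
	\|\dot z(t)\|_\V+\|\ddot z(t)\|_\calH\lesssim e^{K(1+t)}\,\mathsf D
\]
for almost all $t$. The chain rule and H\"older's inequality further imply, with $\tilde u=u$ in the definition of $w$,
\[
	\|f(z(t))\|_\calH\le\mathsf D+C\int_0^tw\,\|\dot z\|_\V\ds.
\]
The claim follows from $\K z=f(z)-\ddot z$ and~\eqref{eq:global}, after enlarging $C$.
\end{proof}

\begin{remark}
For the data of Corollary~\ref{cor:regularity}, the solution on $[0,T]$ does not change if $f_\Omega$ and $f_\Gamma$ are cut off at a level determined by $T$ and the data. The truncated nonlinearities satisfy the Lipschitz condition used in~\cite{AltM26}. We do not address the regularity of the semi-discrete solution, which is assumed there as well.
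\end{remark}

\subsection{Convergence}
We finally turn to the splitting scheme. For negative times, we continue the exact flux $\lambda$ by the history of the scheme.

\begin{theorem}\label{thm:convergence}
Let $T>0$ and $k\ge1$. Assume that the initial data of~\eqref{eq:model} have energy at most $\E_0$ and that the history is bounded by $\Lambda$ in $L^\infty(-k\tau,0;L^2(\Gamma))$. Then there are $\tau_0>0$ and $C_*$, depending only on $T$, $k$, $\E_0$, $\Lambda$, and the model, such that for $\tau\le\tau_0$ the solution of~\eqref{eq:scheme} satisfies
\begin{align}
	\max_{[0,T]}\big(\|\hat u-u\|_2+\|\hat p-p\|_{L^2(\Gamma)}\big)&\le C_*\,\tau,\label{eq:weakerror}\\
	\max_{[0,T]}\state{\hat u-u}&\le C_*\,\|E^k\lambda\|_{L^1(0,T;L^2(\Gamma))}.\label{eq:strongerror}
\end{align}
\end{theorem}
\begin{proof}
In this proof, constants may also depend on $T$, $k$, $\E_0$, and $\Lambda$. Let $t^*\in(0,T]$ be maximal such that $\|\hat p-p\|_{L^6(\Gamma)}\le1$ on $[0,t^*]$. In particular, $\|\hat p\|_{L^6(\Gamma)}\lesssim1$ on this interval.

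\emph{Stability.}
For $t\le t^*$, let $\bar\E(t)$ be the maximal energy of $\hat z$ on $[0,t]$. Estimate~\eqref{eq:rellich} and the bound on the history give
\[
	\|\hat\lambda\|_{L^2(\Sigma_{[-k\tau,t]})}^2\lesssim\bar\E(t).
\]
The energy balance for~\eqref{eq:perturbed} contains the additional term $\int_\Gamma(E^k\hat\lambda)\,\dot{\hat p}$. Therefore,
\[
	\bar\E(t)\le\E_0+C\,\bar\E(t)^{1/2}\Big(\int_0^t\bar\E\ds\Big)^{1/2}.
\]
Young's inequality and Gr\"onwall's lemma yield $\bar\E(t^*)\lesssim1$. Hence, Theorem~\ref{thm:main} applies to $\hat u$ on subintervals of length at most one. Together with Theorem~\ref{thm:global}, we obtain $\int_0^{t^*}w\ds\lesssim1$, where $w$ is the weight in~\eqref{eq:lip} for the pair $\hat z,z$.

\emph{Error in $L^2$.}
The error $e_z=\hat z-z$ satisfies
\[
	e_z(t)=\int_0^t\frac{\sin((t-s)\sqrt\K)}{\sqrt\K}\big(f(\hat z)-f(z)+(0,E^k\hat\lambda)\big)\ds.
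\]
Since $\V\subset L^6(\Omega)\times L^6(\Gamma)$, the second bound in~\eqref{eq:lip} shows $\|f(\hat z)-f(z)\|_{\V^*}\lesssim w\,\|e_z\|_\calH$. Moreover, $(0,E^k\hat\lambda)=\dot\varrho$ with
\[
	\varrho(t)=\int_{t-\tau}^t(0,E^{k-1}\hat\lambda)\ds,\qquad\|\varrho(0)\|_\calH+\|\varrho\|_{L^1(0,t^*;\calH)}\lesssim\tau.
\]
After an integration by parts, the contribution of this term to $e_z(t)$ equals
\[
	-\frac{\sin(t\sqrt\K)}{\sqrt\K}\,\varrho(0)+\int_0^t\cos((t-s)\sqrt\K)\,\varrho(s)\ds.
\]
We conclude that $\|e_z(t)\|_\calH\lesssim\tau+\int_0^tw\,\|e_z\|_\calH\ds$, and Gr\"onwall's lemma gives~\eqref{eq:weakerror} on $[0,t^*]$. By interpolation,
\[
	\|\hat p-p\|_{L^6(\Gamma)}\lesssim\|\hat p-p\|_{L^2(\Gamma)}^{1/3}\|\hat p-p\|_{H^1(\Gamma)}^{2/3}\lesssim\tau^{1/3}.
\]
For small $\tau_0$, this is at most $\frac12$, so that $t^*=T$.

\emph{Error in the state norm.}
Let $\delta(t)=\max_{[0,t]}\state{\hat u-u}$. We apply~\eqref{eq:rellich} with $W=0$ to $\hat u-u$ and use~\eqref{eq:lip}. This gives
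\[
	\|\hat\lambda-\lambda\|_{L^2(\Sigma_{[0,t]})}\lesssim\delta(t)+\int_0^tw\,\delta\ds\lesssim\delta(t),
\]
while $\hat\lambda-\lambda=0$ for negative times. We split $E^k\hat\lambda=E^k\lambda+E^k(\hat\lambda-\lambda)$. The energy identity for the linear equation satisfied by $e_z$ then yields
\[
	\delta(t)^2\lesssim\int_0^tw\,\delta^2\ds+\delta(t)\,\|E^k\lambda\|_{L^1(0,T;L^2(\Gamma))}+\delta(t)\Big(\int_0^t\delta^2\ds\Big)^{1/2}.
\]
Young's inequality and Gr\"onwall's lemma prove~\eqref{eq:strongerror}.
\end{proof}

\begin{remark}
Translations are continuous in $L^1$, and the history contributes at most $C\tau$ to the right-hand side of~\eqref{eq:strongerror}. Hence, the splitting converges in the state norm for every initial state of finite energy. If the continued flux is bounded in $W^{k,1}(-k\tau,T;L^2(\Gamma))$, then~\eqref{eq:strongerror} gives order $k$.
\end{remark}

%=============================================================================
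\section{Conclusion}
We have bounded the Strichartz norm of energy-critical waves on any smooth bounded domain in $\R^3$ by the energy and the boundary trace. As a result, the problems with kinetic, Dirichlet, and feedback conditions have global flows whose stability constants depend only on the energy and on time. The same holds for the constant in the $L^2$-error bound of the bulk--surface splitting. We have made no attempt to optimize the exponent in Theorem~\ref{thm:main}. Uniqueness is proved within the class $L^4L^{12}$, and pure Neumann conditions are not covered, since they do not control the trace in $H^1$. The extension of Theorem~\ref{thm:convergence} to fully discrete schemes remains open.

%=============================================================================
\begin{thebibliography}{KalSZ16}

\bibitem[Alt23]{Alt23}
R.~Altmann.
Splitting schemes for the semi-linear wave equation with dynamic boundary conditions.
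\emph{Comput. Math. Appl.}, 151:12--20, 2023.

\bibitem[AM26]{AltM26}
R.~Altmann and R.~Morandin.
Second-order bulk--surface splitting for the wave equation with kinetic boundary conditions.
arXiv preprint, June 2026.

\bibitem[BG99]{BahG99}
H.~Bahouri and P.~G\'erard.
High frequency approximation of solutions to critical nonlinear wave equations.
\emph{Amer. J. Math.}, 121:131--175, 1999.

\bibitem[BS98]{BahS98}
H.~Bahouri and J.~Shatah.
Decay estimates for the critical semilinear wave equation.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 15:783--789, 1998.

\bibitem[BSS09]{BlaSS09}
M.~D. Blair, H.~F. Smith, and C.~D. Sogge.
Strichartz estimates for the wave equation on manifolds with boundary.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1817--1829, 2009.

\bibitem[Bou99]{Bou99}
J.~Bourgain.
Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case.
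\emph{J. Amer. Math. Soc.}, 12:145--171, 1999.

\bibitem[BLP08]{BurLP08}
N.~Burq, G.~Lebeau, and F.~Planchon.
Global existence for energy critical waves in 3-D domains.
\emph{J. Amer. Math. Soc.}, 21:831--845, 2008.

\bibitem[BP09]{BurP09}
N.~Burq and F.~Planchon.
Global existence for energy critical waves in 3-D domains: Neumann boundary conditions.
\emph{Amer. J. Math.}, 131:1715--1742, 2009.

\bibitem[CDL26]{CaoDL26}
J.~Cao, B.~D\"orich, and B.~Li.
Finite element exponential integration for rough solutions of nonlinear wave equations. Part II: Dynamic boundary conditions on curved domains.
arXiv:2607.18320, 2026.

\bibitem[CK01]{ChrK01}
M.~Christ and A.~Kiselev.
Maximal functions associated to filtrations.
\emph{J. Funct. Anal.}, 179:409--425, 2001.

\bibitem[GG01]{GalG01}
I.~Gallagher and P.~G\'erard.
Profile decomposition for the wave equation outside a convex obstacle.
\emph{J. Math. Pures Appl.}, 80:1--49, 2001.

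\bibitem[Gol06]{Gol06}
G.~R. Goldstein.
Derivation and physical interpretation of general boundary conditions.
\emph{Adv. Differential Equ.}, 11:457--480, 2006.

\bibitem[Gri90]{Gri90}
M.~G. Grillakis.
Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity.
\emph{Ann. of Math.}, 132:485--509, 1990.

\bibitem[HL20]{HocL20}
M.~Hochbruck and J.~Leibold.
Finite element discretization of semilinear acoustic wave equations with kinetic boundary conditions.
\emph{Electron. Trans. Numer. Anal.}, 53:522--540, 2020.

\bibitem[HL21]{HocL21}
M.~Hochbruck and J.~Leibold.
An implicit--explicit time discretization scheme for second-order semilinear wave equations with application to dynamic boundary conditions.
\emph{Numer. Math.}, 147:869--899, 2021.

\bibitem[KSZ16]{KalSZ16}
V.~Kalantarov, A.~Savostianov, and S.~Zelik.
Attractors for damped quintic wave equations in bounded domains.
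\emph{Ann. Henri Poincar\'e}, 17:2555--2584, 2016.

\bibitem[KZ90]{KomZ90}
V.~Komornik and E.~Zuazua.
A direct method for the boundary stabilization of the wave equation.
\emph{J. Math. Pures Appl.}, 69:33--54, 1990.

\bibitem[LLT86]{LasLT86}
I.~Lasiecka, J.-L. Lions, and R.~Triggiani.
Non homogeneous boundary value problems for second order hyperbolic operators.
\emph{J. Math. Pures Appl.}, 65:149--192, 1986.

\bibitem[Lau11]{Lau11}
C.~Laurent.
On stabilization and control for the critical Klein--Gordon equation on a 3-D compact manifold.
\emph{J. Funct. Anal.}, 260:1304--1368, 2011.

\bibitem[Nak99]{Nak99}
K.~Nakanishi.
Scattering theory for the nonlinear Klein--Gordon equation with Sobolev critical power.
\emph{Internat. Math. Res. Notices}, 1999(1):31--60, 1999.

\bibitem[RS25]{RufS25}
M.~Ruff and R.~Schnaubelt.
Error analysis of the Lie splitting for semilinear wave equations with finite-energy solutions.
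\emph{Discrete Contin. Dyn. Syst.}, 2025.

\bibitem[SZ20]{SavZ20}
A.~Savostianov and S.~Zelik.
Uniform attractors for measure-driven quintic wave equations.
\emph{Russian Math. Surveys}, 75:253--320, 2020.

\bibitem[SS94]{ShaS94}
J.~Shatah and M.~Struwe.
Well-posedness in the energy space for semilinear wave equations with critical growth.
\emph{Internat. Math. Res. Notices}, 1994(7):303--309, 1994.

\bibitem[SS00]{SmiS00}
H.~F. Smith and C.~D. Sogge.
Global Strichartz estimates for nontrapping perturbations of the Laplacian.
\emph{Comm. Partial Differential Equations}, 25:2171--2183, 2000.

\bibitem[Tao06]{Tao06}
T.~Tao.
Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions.
\emph{Dyn. Partial Differ. Equ.}, 3:93--110, 2006.

\bibitem[Vit17]{Vit17}
E.~Vitillaro.
On the wave equation with hyperbolic dynamical boundary conditions, interior and boundary damping and source.
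\emph{Arch. Ration. Mech. Anal.}, 223:1183--1237, 2017.

\bibitem[Vit18]{Vit18}
E.~Vitillaro.
On the wave equation with hyperbolic dynamical boundary conditions, interior and boundary damping and supercritical sources.
\emph{J. Differential Equations}, 265:4873--4941, 2018.

\end{thebibliography}

%=============================================================================
\appendix
\section{Technical lemmas}\label{app}
We first supply the proof omitted in Section~\ref{sect:model}.

\begin{proof}[Proof of Lemma~\ref{lem:LLT}]
Let $u$ be smooth, $W=0$, and $\bar e=\max_I\int_\Omega e$. From~\eqref{eq:energy} and~\eqref{eq:rellich}, we obtain
\begin{align*}
	\bar e&\lesssim\int_\Omega e(t_0)+\|G\|_{L^1_IL^2}^2+\|\lambda\|_{L^2(\Sigma_I)}\|\dot p\|_{L^2(\Sigma_I)},\\
	\|\lambda\|_{L^2(\Sigma_I)}^2&\lesssim(1+|I|)\,\bar e+\|G\|_{L^1_IL^2}^2+\|\nabla_\Gamma p\|_{L^2(\Sigma_I)}^2.
\end{align*}
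Young's inequality and $\|u(t)\|_2\le\|u^0\|_2+|I|\max_I\|\dot u\|_2$ give~\eqref{eq:LLT}, with a constant that depends only on $\Omega$ and an upper bound for $|I|$.

For general data, choose $p_j\in C^\infty(\Sigma_I)$ with $p_j\to p$ in $H^1(\Sigma_I)$. Then $p_j(t_0)\to\tr u^0$ in $H^{1/2}(\Gamma)$. We approximate the three functions
\[
	u^0-\D\tr u^0\in H^1_0(\Omega),\qquad\dot u^0-\D\dot p_j(t_0)\in L^2(\Omega),\qquad G-\D\ddot p_j\in L^1_IL^2
\]
up to an error $1/j$ by smooth functions with compact support in $\Omega$ and $(t_0,t_1)\times\Omega$, respectively. The solution $y_j$ of the wave equation with these data and homogeneous Dirichlet conditions is smooth on $I\times\overline\Omega$. The data of $u_j=y_j+\D p_j$ converge to the given ones. By~\eqref{eq:LLT}, the functions $u_j$ converge in $\Y(I)$ to a solution, and their normal derivatives converge in $L^2(\Sigma_I)$.

The difference of two solutions solves the homogeneous Dirichlet problem with zero data and therefore vanishes. In particular, every element of $\Y(I)$ is the limit of such a sequence $u_j$. This proves the density and extends~\eqref{eq:LLT} to $\Y(I)$.
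\end{proof}

The last lemma is a variant of the pigeonhole argument in~\cite{Bou99}.

\begin{lemma}\label{lem:selection}
Let $L\ge5$ and $m\ge1$ be integers. Consider $L^{2m}$ consecutive compact intervals of positive length, each containing a marked time. Possibly after reversing time, one can select $m$ of them, with marked times $t_1<\dots<t_m$ and lengths $r_1,\dots,r_m$, and find $d_1,\dots,d_m>0$ such that~\eqref{eq:selected} holds.
\end{lemma}
\begin{proof}
We construct nested blocks $\mathcal B_1\supset\dots\supset\mathcal B_{2m+1}$, where $\mathcal B_i$ consists of $L^{2m+1-i}$ consecutive intervals and $\mathcal B_1$ is the given family.

For $i\le2m$, let $d_i$ be the distance between the marked times of the first and the last interval of $\mathcal B_i$. Divide $\mathcal B_i$ into $L$ consecutive blocks with equally many intervals. The $L-2$ inner blocks lie between these two marked times. Hence, $d_i>0$, and one of the inner blocks has total length at most $d_i/(L-2)\le d_i/3$. We take this block as $\mathcal B_{i+1}$. One of the two marked times has distance at least $d_i/3$ from $\mathcal B_{i+1}$. We select the corresponding interval and denote its marked time by $t_i$ and its length by $r_i$.

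For $j>i$, the block $\mathcal B_j$ and the $j$-th selected interval are contained in $\mathcal B_{i+1}$. Thus,
\[
	\frac{d_i}3\le|t_j-t_i|\le d_i,\qquad\max\{r_j,d_j\}\le\frac{d_i}{L-2}.
\]
Each $t_i$ lies either before or after $\mathcal B_{i+1}$, and one of these cases occurs for at least $m$ indices. After reversing time if necessary, it is the first one. Keeping $m$ of these indices proves the lemma.
\end{proof}

\end{document}
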